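\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}
\def\RR{\mathbb R}\def\FF{\mathbb F}
\def\aen{\mathfrak a}\def\ben{\mathfrak b}\def\gen{\mathfrak g}
\def\hen{\mathfrak h}\def\len{\mathfrak l}\def\sen{\mathfrak s}
\def\Oc{\mathcal O}\def\Ec{\mathcal E}\def\Jc{\mathcal J}\def\Yc{\mathcal Y}
\def\on{\operatorname}
\def\Lie{{\on{Lie}}}\def\DR{{\on{DR}}}\def\Aut{\on{Aut}}\def\Hom{\on{Hom}}
\def\Sym{\on{Sym}}\def\Sect{\on{Sect}}\def\Aff{\on{Aff}}
\def\lra{\longrightarrow}\def\wh{\widehat}\def\ol{\overline}
\def\hot{\mathbin{\widehat\otimes}}

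\title{Gelfand-Fuchs cohomology in $p$-adic geometry\\ and automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A^\dagger$ be the weak completion of the coordinate ring of a flat affine
scheme over $\ZZ_p$, $p$ odd, with smooth generic fiber. Let $G$ be the group of
automorphisms of $A^\dagger$ which are trivial modulo $p$. We determine the
continuous $\QQ_p$-cohomology of this infinite-dimensional group. It is
finite-dimensional in every degree, and is the cohomology of the Gelfand-Fuchs
space of sections formed over the overconvergent de Rham complex. In the case of
the polydisc this answers the $p$-adic versions of two questions on foliations:
all Gelfand-Fuchs classes are independent on $G$, and there are no other classes.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section*{Introduction}

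\paragraph{Description of the result.}
Let $X$ be a smooth affine variety of dimension $n$ in characteristic $0$.
Hennion and Kapranov \cite{HK} proved a conjecture of Feigin: the Lie algebra
$T(X)$ of vector fields has the cohomology of the space of sections of a
fibration $\underline Y_X\to X_{\rm an}$. Its fiber is the Gelfand-Fuchs skeleton
$Y_n$, whose cohomology is that of the Lie algebra $W_n$ of formal vector fields.
As a rule, $T(X)$ does not come from a group of automorphisms of $X$. Over
$\ZZ_p$, however, vector fields can be integrated, and our subject is the
cohomology of the resulting group.

Let $p$ be an odd prime and $A$ a flat finitely generated $\ZZ_p$-algebra such
that $X=\on{Spec}A[1/p]$ is smooth of pure dimension $n\geq1$. Let $A^\dagger$ be
its weak completion in the sense of Monsky and Washnitzer \cite{MW}, and
$X^\dagger$ the corresponding dagger space. Put
\[
G=\on{Ker}\bigl\{\Aut_{\ZZ_p}(A^\dagger)\lra\Aut(A/p)\bigr\}.
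\]
This is an increasing union of pro-$p$ groups $G_m$, given by bounds on the rate
of overconvergence. We write $H^\bullet(G,\QQ_p)$ for the cohomology of the
cochains which are continuous on each $G_m$. No analyticity is required of them.

Let $L$ be the minimal $L_\infty$-model of $Y_n$. The Chern forms of $X$ twist
$\Omega^\bullet(X^\dagger)\otimes L$ into an $L_\infty$-algebra $\sen^\dagger$,
see \S\ref{ss:model}. This is the usual algebraic model of a space of sections,
with the overconvergent de Rham complex playing the role of the base.

\begin{thmA}
{\rm(a)} We have $H^\bullet(G,\QQ_p)\simeq H^\bullet_\Lie(\sen^\dagger)$.

{\rm(b)} The spaces $H^k(G,\QQ_p)$ are finite-dimensional. They vanish for
$0<k\leq n$, and
$H^{n+1}(G,\QQ_p)\simeq H^n_\DR(X^\dagger)^*\otimes H^{2n+1}_\Lie(W_n)$.

{\rm(c)} Suppose that $H^\bullet_\DR(X)\to H^\bullet_\DR(X^\dagger)$ is
bijective. Then $H^\bullet(G,\QQ_p)\simeq H^\bullet_\Lie(T(X))$. Consequently,
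for any embedding $\QQ_p\subset\CC$,
\[
H^\bullet(G,\QQ_p)\otimes\CC\simeq H^\bullet\bigl(\Sect(\underline Y_X/X_{\rm an}),\CC\bigr).
\]
\end{thmA}

The isomorphisms are those of graded vector spaces. Parts (a) and (b) need no
assumption on the reduction. The assumption of (c) holds if $\on{Spec}A$ is the
complement of a relative normal crossings divisor in a smooth proper
$\ZZ_p$-scheme \cite{BC}. So it holds at almost all primes for a variety
over $\QQ$.

\begin{thmB}
For $A=\ZZ_p[x_1,\dots,x_n]$ we have
$H^\bullet(G,\QQ_p)\simeq H^\bullet_\Lie(W_n)$. Moreover, $H^\bullet_\Lie(W_n)$
is a direct summand of the continuous $\QQ_p$-cohomology of the profinite group
$\Aut\,\ZZ_p[\![x_1,\dots,x_n]\!]$.
\end{thmB}

\paragraph{Relation to the theory of foliations.}
Gelfand-Fuchs classes are of geometric interest as characteristic classes of
foliations and of flat bundles. Bott and Haefliger \cite{BH} constructed a map
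\[
H^\bullet_\Lie(W_n)\lra H^\bullet(B\ol\Gamma_n,\RR),
\]
where $B\ol\Gamma_n$ classifies framed foliations of codimension $n$. The
theorems of Mather-Thurston \cite{Th} and Segal \cite{Se} relate this space to
flat bundles. There are two classical questions.
\begin{itemize}
\item[(1)] Is this map injective? Many classes are known to be independent, see
\cite{Fu,Hu}, but the general case is open.
\item[(2)] Is $B\ol\Gamma_n$, like $Y_n$, $2n$-connected? This is the
Haefliger-Thurston conjecture. It amounts to the vanishing of the characteristic
classes of trivialized flat bundles with compact $n$-dimensional fiber in degrees
$\leq n$.
\end{itemize}
Theorems A and B answer the $p$-adic forms of both questions with rational
coefficients, and determine all the higher cohomology as well. They cannot be
obtained by restricting to $p$-adic Lie subgroups, since for $n\geq2$ these miss
some of the classes (Remark \ref{rem:finite}).

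A continuous $p$-adic cochain is a limit of cochains on finite groups. Thus our
classes are detected, up to bounded torsion, on finite groups of automorphisms of
the rings $A/p^N$ (Corollary \ref{cor:finite}). The real van Est theorem for
differentiable cochains has no consequence of this kind.

\paragraph{Method of proof: Lazard theory and the diagonal filtration.}
Lazard \cite{La} compared group and Lie algebra cohomology in finite rank; see
\cite{HKN} for an integral form. Beilinson \cite[\S4]{Be} removed the restriction
on the rank by working with pro-complexes up to isogeny. Our Theorem
\ref{thm:lazard} is a variant of his result for compact Lie algebras. We give a
short direct proof, as we need a comparison map given by a universal formula. The
argument modulo $p$ is the one known for uniform groups of finite rank \cite{BP}.

The groups $G_m$ themselves need not satisfy the hypotheses of this theorem.
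However, each of them has a subgroup of finite index lying in a group that does,
at the price of increasing $m$. This reduces the problem to the Lie algebra of
overconvergent vector fields, with completed chains.

To compute its homology we use the diagonal filtration of Gelfand and Fuchs
\cite{GF}. Its algebraic form, by completion along the diagonals, is taken from
\cite{HK}. The passage to the complex topology used there is not available for
$X^\dagger$. We replace it by an explicit local morphism $T(X)\to\Omega^\bullet(X)\otimes L$,
modelled on the $C^\infty$ constructions of Haefliger \cite{Ha} and Bott-Segal
\cite{BS}, together with a local-to-global principle (Theorem \ref{thm:local}).

\paragraph{What remains open.}
We do not settle the real questions (1) and (2). Nor do we prove that our classes
stay independent when $G$ is made discrete. For $\Aut\,\ZZ_p[\![x_1,\dots,x_n]\!]$
we obtain a direct summand and do not know whether its complement is zero.

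\paragraph{Organization of the paper.}
Chapter \ref{s:not} collects two lemmas on compact modules. Chapter \ref{s:laz}
treats Lazard's isomorphism. In Chapter \ref{s:diag} we prove the local-to-global
principle, and in Chapter \ref{s:char} we apply it to vector fields. Chapter
\ref{s:group} deals with the group $G$. It contains the proofs of Theorems A and B
and some examples.

\section{Notations and conventions}\label{s:not}

\paragraph{Basic notations.}
We put $K=\QQ_p$, $B=A[1/p]$ and $B_k=B^{\otimes k}$. We write $T=T(X)$ and
$\Omega^\bullet=\Omega^\bullet(X)$. Cochains of $W_n$ are continuous for the adic
topology. Cochains of a profinite group are continuous.

\paragraph{Compact modules.}
A \emph{compact module} is a torsion-free abelian pro-$p$ group, i.e., a product
of copies of $\ZZ_p$. Such modules are projective among abelian pro-$p$ groups,
and their closed submodules are again compact modules. So their complexes satisfy
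the universal coefficient and K\"unneth formulas for the continuous dual
$\Hom(-,\ZZ_p)$ and for $\hot$. We will use Baire's theorem in the following form.
\begin{itemize}
\item[(B)] If an abelian pro-$p$ group $M$ is the union of an increasing sequence
of closed subgroups, then one of them contains $p^tM$ for some $t$.
\end{itemize}

\begin{lem}\label{lem:baire}
Let $(C_m)$, $(C'_m)$ be inductive sequences of chain complexes of compact
modules, uniformly bounded below. Put $C=\varinjlim C_m[1/p]$ and
$C'=\varinjlim C'_m[1/p]$. Suppose that each $H_k(C)$ is finite-dimensional.

{\rm(a)} The tower $H^k(\Hom(C_m,\ZZ_p))[1/p]$ is pro-isomorphic to $H_k(C)^*$.

{\rm(b)} The map $C\otimes_KC'\to\varinjlim\,(C_m\hot C'_m)[1/p]$ is a
quasi-isomorphism.
\end{lem}

\begin{proof}
Fix a bound on the degrees. Cycles representing a basis of $H_\bullet(C)$ up to
this bound define, for large $m$, a map $F\to C_m$ from a finite free complex with
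zero differential. Let $Q_m$ be its cone. In our range
$\varinjlim H_j(Q_m)[1/p]=0$. So $H_j(Q_m)$ is the union of the kernels of the
maps $p^t\colon H_j(Q_m)\to H_j(Q_{m'})$, which are closed. By (B), one of these
maps is zero.

The universal coefficient and K\"unneth sequences have two outer terms. Hence,
applying the previous statement twice, we find that a $p$-power multiple of some
transition map vanishes on the (co)homology of $\Hom(Q_m,\ZZ_p)$ and of
$Q_m\hot C'_{l}$, in a range which grows with the bound. This gives (a) and (b).
\end{proof}

\paragraph{Weak completions.}
Let $\wh A$ be the $p$-adic completion of $A$. It is torsion-free. Fix generators
$x_1,\dots,x_r$ of $A$, and let $F_d\subset\wh A$ be the image of the polynomials
of degree $\leq d$ in them. Then $A^\dagger$ is the union of the compact modules
\begin{equation}\label{eq:Am}
A_m=\Bigl\{\sum\nolimits_{j\geq0}p^ja_j \Bigm| a_j\in F_{m(j+1)}\Bigr\}\subset\wh A .
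\end{equation}
Put $B_k^\dagger=(A^{\otimes k})^\dagger[1/p]$. We use the following standard
facts \cite{MW,Ful}. The ring $B_k^\dagger$ is Noetherian and flat over $B_k$.
Weak completion commutes with passing to quotient rings. Differential operators
extend to weak completions.

For a finitely generated projective $B_k$-module $E$ put
$E^\dagger=B_k^\dagger\otimes_{B_k}E$. It lies in the Banach space obtained from
$E$ by $p$-adic completion. An \emph{exhaustion} of $E^\dagger$ is an increasing
sequence of compact submodules $E_m$ of this Banach space with
$\bigcup E_m[1/p]=E^\dagger$.

\begin{lem}\label{lem:tensor}
Let $E,E'$ be finitely generated projective modules over $B_k$ and $B_l$. For any
exhaustions we have $\varinjlim\,(E_m\hot E'_m)[1/p]=(E\boxtimes E')^\dagger$.
\end{lem}

\begin{proof}
By (B), any two exhaustions are contained in each other up to a change of index
and a power of $p$. So the left side does not depend on them, and is an additive
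functor of $E$ and of $E'$. We may therefore take $E=B_k$, $E'=B_l$, with the
exhaustions \eqref{eq:Am}.

Products of elements with linear growth of degrees have linear growth, so the map
is defined. For surjectivity, consider a term $p^ja\otimes a'$ with $a,a'$ of
degree $\leq m(j+1)$. Dividing $j$ as evenly as possible between the factors
places this term in $E_{2m}\otimes E'_{2m}$, and such terms tend to $0$ as
$j\to\infty$.

For injectivity, choose orthonormal bases of the two Banach spaces, with
coordinates $\lambda_a$ and $\lambda'_b$. Let $u\in E_m\hot E'_m$ be killed by all
$\lambda_a\otimes\lambda'_b$. Then $(\lambda_a\otimes1)u=0$ in $E'_m$ for all $a$.
Hence $(1\otimes\mu)u=0$ in $E_m$ for every continuous functional $\mu$ on $E'_m$.
So $u=0$.
\end{proof}

The de Rham complex $\Omega^\bullet(X^\dagger)=(\Omega^\bullet)^\dagger$ has
finite-dimensional cohomology, by a theorem of Gro\ss e-Kl\"onne \cite{GK}. It has
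an exhaustion by subcomplexes: add to each term of an exhaustion its image under
$d$. The two lemmas then show that
\begin{equation}\label{eq:kunneth}
\Omega^\bullet(X^\dagger)^{\otimes k}\lra\Omega^\bullet\bigl((X^k)^\dagger\bigr)
\quad\text{is a quasi-isomorphism.}
\end{equation}

\numberwithin{equation}{subsection}

\section{Lazard's isomorphism in infinite rank}\label{s:laz}

\subsection{Cohomology modulo $p$}

Let $\len$ be a compact module with a continuous Lie bracket. For $s\geq2$ put
$\hen=p^s\len$, so that $[\hen,\hen]\subset p^s\hen$.

Call a Lie series \emph{tame} if, for each $r$, its part containing $r$ brackets
is a combination of Lie monomials with coefficients in $p^{-r}\ZZ_{(p)}$. The
Hausdorff series $x*y$ is tame \cite[II \S8]{Bo}, and tameness is preserved under
substitution. When evaluated on $\hen$, the part with $r$ brackets lies in
$p^{(s-1)r}\hen$. So $H=(\hen,*)$ is a pro-$p$ group, and
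\begin{equation}\label{eq:abelian}
x*y\equiv x+y \pmod{p^{s-1+j}\hen}\qquad\text{for } x\in\hen,\ y\in p^j\hen .
\end{equation}
Put $E=\hen/p\hen$ and let $E^\vee$ be its continuous dual over $\FF_p$.

\begin{prop}\label{prop:modp}
The cup product $\Lambda^\bullet E^\vee\to H^\bullet(H,\FF_p)$ is an isomorphism.
\end{prop}

\begin{proof}
We have $H=\varprojlim Q_j$, where $Q_j=H/p^j\hen$. Here $Q_1=E$, and $Q_{j+1}$ is
a central extension of $Q_j$ by $p^j\hen/p^{j+1}\hen\simeq E$. Let
$y_j\colon E^\vee\to H^2(Q_j,\FF_p)$ be its transgression. The subgroup
$p^{j-1}\hen/p^{j+1}\hen$ of $Q_{j+1}$ is isomorphic to the additive group
$\hen/p^2\hen$. So the restriction of $y_j$ to $p^{j-1}\hen/p^j\hen\simeq E$ is,
up to sign, the Bockstein $\beta$. We claim that
\[
H^\bullet(Q_j,\FF_p)=\Lambda(E^\vee)\otimes\Sym(y_jE^\vee).
\]
For $j=1$ this is the cohomology of an elementary abelian group. Assume it for
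$j$. The spectral sequence of $Q_{j+1}\to Q_j$ has
\[
E_2=\bigl(\Lambda(E^\vee)\otimes\Sym(y_jE^\vee)\bigr)\otimes
\bigl(\Lambda(E^\vee)\otimes\Sym(\beta E^\vee)\bigr).
\]
On the second copy of $E^\vee$ we have $d_2=y_j$. The classes in $\beta E^\vee$
are permanent cycles, being restrictions of classes in $y_{j+1}E^\vee$. Therefore
$E_3=E_\infty=\Lambda(E^\vee)\otimes\Sym(\beta E^\vee)$, which gives the claim for
$j+1$. Since $y_j$ vanishes on $Q_{j+1}$, only $\Lambda(E^\vee)$ survives in the
limit.
\end{proof}

\subsection{The van Est map}

Let $\Lambda^\bullet$ be the complex of continuous alternating $\ZZ_p$-valued
forms on $\hen$. We put $H^\bullet_\Lie(\hen,K)=H^\bullet(\Lambda^\bullet)[1/p]$.
For $x_1,\dots,x_j\in\hen$ consider the geodesic simplex in cubical coordinates,
\[
\gamma=t_1\bigl(x_1*t_2(x_2*\cdots*t_jx_j)\bigr).
\]
For $\alpha\in\Lambda^j$ put
\[
(I\alpha)(x_1,\dots,x_j)=\int_{[0,1]^j}\alpha(\omega_1,\dots,\omega_j)\,dt_1\cdots dt_j,
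\qquad
\omega_i=\frac{1-e^{-\on{ad}\gamma}}{\on{ad}\gamma}\,\frac{\partial\gamma}{\partial t_i}.
\]
This is a universal series with rational coefficients, each term being the
integral of a polynomial in the $t_i$. For a real nilpotent group it is the
integral of the left invariant form $\alpha$ over the simplex. By Stokes' formula,
applied to free nilpotent groups, $I$ formally intertwines the Lie and group
differentials.

\begin{thm}\label{thm:lazard}
For each $k$ there is $s(k)$, independent of $\len$, with the following property.
If $s\geq s(k)$, then the series $I$ converges in degrees $\leq k+1$ and induces
isomorphisms
\[
H^j_\Lie(\hen,K)\lra H^j(H,K),\qquad j\leq k.
\]
They commute with continuous homomorphisms of Lie algebras. Their inverses take
integral classes to integral classes.
\end{thm}

\begin{proof}
Put $N=(k+1)!$ and $t=v_p(N)+1$. Let $j\leq k+1$. The $\omega_i$ are tame. The
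part of the integrand with $r$ brackets has degree $<r+j$ in each $t_i$. So its
integral has valuation at least $(s-1)r-j\log_p(r+j)$. Choose $s(k)>t$ so large
that this is $\geq t$ for all $r\geq1$ and $s\geq s(k)$. The series then converges
uniformly. Its term without brackets is $\alpha/j!$. Thus $NI$ is integral, and
\begin{equation}\label{eq:I}
NI\alpha\equiv(N/j!)\,\alpha \pmod{p^t}.
\end{equation}

Let $C^\bullet$ be the complex of $\ZZ_p$-valued cochains of $H$. By
\eqref{eq:abelian}, linear forms on $\hen$ are homomorphisms $H\to\ZZ/p^t$. The
complex $\Lambda^\bullet/p^t$ is the exterior algebra on them, with zero
differential. Choosing ordered cup products of basis elements, we get a chain map
$u\colon\Lambda^\bullet/p^t\to C^\bullet/p^t$. By Proposition \ref{prop:modp}, it
is a quasi-isomorphism modulo $p$. The right side of \eqref{eq:I} is an alternated
cup product, so it is cohomologous to $Nu(\alpha)$.

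Choose a graded complement to the cocycles in $C^\bullet/p$, and lift it to a
$p$-complete direct summand $D\subset C^\bullet$. Then $D\oplus dD$ is a
contractible subcomplex, and is a direct summand in each degree. The quotient map
$\pi\colon C^\bullet\to M^\bullet$ is a quasi-isomorphism onto a $p$-complete
torsion-free complex with $d_M\equiv0\pmod p$.

The chain map $\pi u\colon\Lambda^\bullet/p^t\to M^\bullet/p^t$ is bijective
modulo $p$, hence bijective. Therefore $d_M\equiv0\pmod{p^t}$, and $\pi$ kills
coboundaries modulo $p^t$. It follows that $\pi NI\equiv N\pi u\pmod{p^t}$. As
$t>v_p(N)$, the map $\pi I$ is integral and congruent to $\pi u$ modulo $p$. So
$\pi I\colon\Lambda^j\to M^j$ is an isomorphism for $j\leq k+1$, and it commutes
with the differentials. All assertions follow, naturality being clear from the
formula for $I$.
\end{proof}

\section{Local $L_\infty$-algebras and the diagonal filtration}\label{s:diag}

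\subsection{Chain complexes and jets}

A \emph{local $L_\infty$-algebra} on $X$ is an $L_\infty$-algebra
$\aen=\bigoplus_{i\geq0}\aen_i$, graded homologically, such that the $\aen_i$ are
finitely generated projective $B$-modules and the brackets are polydifferential
operators. A \emph{local morphism} is an $L_\infty$-morphism whose components are
polydifferential operators.

In this chapter $\Oc_k$ stands either for $B_k$ for all $k$, or for $B_k^\dagger$
for all $k$. Put
\[
E_k=\Oc_k\otimes_{B_k}\aen[1]^{\boxtimes k},\qquad
\ol C(\aen)=\bigoplus_{k\geq1}(E_k)_{S_k}.
\]
In homological degree $j$ only the terms with $k\leq j$ occur. The
Chevalley-Eilenberg differential is a sum of differential operators followed by
restrictions to diagonals $X^l\to X^k$. So is the map induced by a local morphism.
Both are therefore defined for either choice of $\Oc_k$. Adding $K$ in degree $0$,
we get the usual chain complex $C_\bullet(\aen)$ for the first choice, and a
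complex $C^\dagger_\bullet(\aen)$ for the second.

The bundle of infinite jets of $\aen$ is a $B$-linear $L_\infty$-algebra. Let
$\Jc(\aen)$ be the reduced complex of its continuous $B$-linear cochains. This is
a complex of projective $B$-modules. Its fiber at a closed point $x$ is the
reduced cochain complex of the formal completion of $\aen$ at $x$.

\begin{thm}\label{thm:local}
Let $f\colon\aen\to\ben$ be a local morphism such that $\Jc(\ben)\to\Jc(\aen)$ is
a quasi-isomorphism. Then $f$ induces quasi-isomorphisms on $C_\bullet$ and on
$C^\dagger_\bullet$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:local}}

\paragraph{Completions.}
For a closed subset $Z\subset X^k$ and a finitely generated projective
$\Oc_k$-module $E$, let $E_Z$ be the completion of $E$ along the ideal of $Z$. By
the Artin-Rees lemma, the ideals $I^s\cap J^s$ and $(IJ)^s$ define the same
topology. Passing to the limit in $s$, we get the exact sequence
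\begin{equation}\label{eq:MV}
0\to E_{Z\cup Z'}\to E_Z\oplus E_{Z'}\to E_{Z\cap Z'}\to0.
\end{equation}
A differential operator of order $r$ lowers the order of vanishing by at most $r$.
Hence all the operators above extend to the completions that we now introduce.

Let $X^k_d\subset X^k$ be the set of tuples with at most $d$ distinct entries. Let
$C^{(d)}$ be the complex obtained from $\ol C$ by completing each $E_k$ along
$X^k_d$. Then $C^{(0)}=0$, and $C^{(d)}=\ol C$ in degrees $\leq d$. It suffices to
show that $f$ is a quasi-isomorphism on each $C^{(d)}$.

Consider also the $d$-th tensor power of $\ol C$, formed with the rings $\Oc_k$:
\[
D_d=\bigoplus_{k_1,\dots,k_d\geq1}(E_{k_1+\cdots+k_d})_{S_{k_1}\times\cdots\times S_{k_d}}.
\]
For a closed $Z\subset X^d$ let $D_d(Z)$ be the complex obtained by completing
each summand along the image of $Z$ under $X^d\to X^{k_1}\times\cdots\times X^{k_d}$.
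The iterated reduced coproduct gives a commutative square of complexes, natural
in $\aen$:
\begin{equation}\label{eq:square}
\begin{array}{ccc}
C^{(d)}&\lra&D_d(X^d)^{S_d}\\
\downarrow&&\downarrow\\
C^{(d-1)}&\lra&D_d(X^d_{d-1})^{S_d}.
\end{array}
\end{equation}

\begin{lem}
The square \eqref{eq:square} is homotopy Cartesian.
\end{lem}

\begin{proof}
The set $X^k_d$ is the union of $Y=X^k_{d-1}$ and of the diagonals
$X^\pi\simeq X^d$, where $\pi$ runs over the partitions of $\{1,\dots,k\}$ into
$d$ blocks. Two different $X^\pi$ meet inside $Y$. Adjoining the $X^\pi$ to $Y$
one at a time and using \eqref{eq:MV}, we get, for $E=E_k$, an exact sequence
\[
0\to E_{X^k_d}\to E_Y\oplus\bigoplus_\pi E_{X^\pi}\to\bigoplus_\pi E_{X^\pi\cap Y}\to0 .
\]
Take $S_k$-coinvariants and sum over $k$. The result is the three-term sequence
associated to the square.
\end{proof}

By induction on $d$, it remains to treat $D_d(X^d)$ and $D_d(X^d_{d-1})$. Partial
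diagonals in $X^d$ are closed under intersection. So \eqref{eq:MV} and induction
on the number of components reduce us to $D_d(Z)$ for a single partial diagonal
$Z\simeq X^e$, where $1\leq e\leq d$.

\paragraph{The case of one diagonal.}
Let $Z\simeq X^e$ be a diagonal in $X^k$ and $E$ a vector bundle on $X^k$. Let
$J_ZE$ be the completion of $\Oc_Z\boxtimes E$ along the graph of $Z\to X^k$. It
has a flat connection along $Z$. Taylor expansion gives a map
\[
E_Z\lra\Omega_Z^\bullet\hot J_ZE,
\]
defined for either choice of the rings $\Oc_k$.

This map is a quasi-isomorphism. Indeed, filter both sides by the order of
vanishing, giving $1$-forms weight $1$. Both filtrations are complete. If $N^*$ is
the conormal bundle of $Z$, the associated graded map is
\[
\Sym(N^*)\otimes E|_Z\lra\Omega_Z^\bullet\otimes\Sym(\Omega^1_{X^k}|_Z)\otimes E|_Z .
\]
This is the Koszul resolution attached to the split exact sequence
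$0\to N^*\to\Omega^1_{X^k}|_Z\to\Omega^1_Z\to0$. It is $B_e$-linear and stays
exact over $\Oc_e$.

Apply this to the summands of $D_d(Z)$. We obtain a natural quasi-isomorphism from
$D_d(Z)$ to a complex with a finite filtration by the degree of forms. The
quotients of this filtration are shifts of the complexes
\begin{equation}\label{eq:quot}
\Hom_{B_e}\Bigl(\,\bigotimes_{i=1}^d\on{pr}_i^*\Jc(\aen),\ \Oc_e\otimes_{B_e}\Omega^b_Z\Bigr),
\end{equation}
where $\on{pr}_i\colon Z\to X$ are the $d$ projections.

The cone of $\Jc(\ben)\to\Jc(\aen)$ is an acyclic complex of projective modules
over a ring of finite global dimension. It is therefore contractible. So this map
is a homotopy equivalence, and so is the induced map on \eqref{eq:quot}. Theorem
\ref{thm:local} is proved. \qed

\section{Overconvergent vector fields}\label{s:char}

\subsection{The Lie algebra of sections}\label{ss:model}

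\paragraph{The universal model.}
Let $P=K[c_1,\dots,c_n]$ with $\deg c_i=2i$, and let $\ol P=P/P^{>2n}$. Let
$\ol P{}'$ be a second copy of $\ol P$, with generators $c_i'$. Put
\[
\Yc=P\otimes\ol P{}'\otimes\Lambda(h_1,\dots,h_n),\qquad dh_i=c_i'-c_i .
\]
This is a semifree dg-module over $P$. The map $\Yc\to\ol P$ given by
$c_i,c_i'\mapsto c_i$ and $h_i\mapsto0$ is a surjective quasi-isomorphism of
$P$-algebras. The fiber
\[
\Yc_0=\Yc\otimes_PK=\ol P{}'\otimes\Lambda(h_1,\dots,h_n)
\]
is the standard model of $Y_n$.

We recall the theorem of Gelfand and Fuchs \cite[\S2.2]{Fu}. The projection
$W_n\to\mathfrak{gl}_n$ is a connection. Its Chern forms and their transgressions
define a quasi-isomorphism $\Yc_0\to C^\bullet(W_n)$.

Let $P\otimes\Sym V\to\ol P$ be the minimal relative Sullivan model. The graded
space $V$ is finite-dimensional in each degree and lies in degrees $\geq2n+1$.
Lift this map to a quasi-isomorphism of $P$-algebras
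$\phi\colon P\otimes\Sym V\to\Yc$. Both sides are semifree, so
$\Sym V\to\Yc_0$ is again a quasi-isomorphism. Thus $L$, defined by
$L_j=(V^{j+1})^*$, is the minimal $L_\infty$-model of $Y_n$. It lies in degrees
$\geq2n$, and $L_{2n}=H^{2n+1}_\Lie(W_n)^*$.

\paragraph{Twisting by the Chern forms.}
Since $X$ is affine, it has a torsion-free algebraic connection $\nabla$. Its
Chern forms give a map $P\to\Omega^\bullet$, and hence a differential on
$\Omega^\bullet\otimes\Sym V$. Dually, we get an $L_\infty$-structure on
\[
\sen=\Omega^\bullet\otimes L,
\]
where $\Omega^b\otimes L_j$ has degree $j-b\geq n$. There is no curvature term,
because $\Omega^b=0$ for $b>n$. The differential of $\sen$ is the de Rham
differential plus terms which raise the degree in $L$. The higher brackets are
$\Omega^\bullet$-multilinear. So $\sen$ is a local $L_\infty$-algebra.

We put $\sen^\dagger=\Omega^\bullet(X^\dagger)\otimes L$. We consider it as an
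abstract $L_\infty$-algebra, with uncompleted chains.

\subsection{The characteristic morphism}

Let $C^\bullet(T;\Omega^\bullet)$ be the commutative dg-algebra of
polydifferential cochains of $T$ with values in $\Omega^\bullet$, on which $T$
acts \emph{trivially}. Its elements are forms on the product of the tangent Lie
algebroid of $X$ with the Lie algebra $T$. They are evaluated on pairs $(\xi,v)$,
where $\xi$ is a tangent vector to $X$ and $v\in T$.

The tangent bundle has two connections along this algebroid, namely
\[
\nabla_{(\xi,v)}=\nabla_\xi,\qquad\nabla'_{(\xi,v)}=\nabla_\xi+a(v),
\qquad a(v)=\on{Lie}_v-\nabla_v=-\nabla v .
\]
On the pairs $(v,v)$ we have $\nabla'_{(v,v)}=\on{Lie}_v$, so the curvature of
$\nabla'$ vanishes on any two of them. At each point of $X$ these pairs span a
subspace of codimension $n$. The entries of the curvature therefore lie in an
ideal generated by $n$ linear forms, and any product of more than $n$ of them is
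zero. This is Bott's vanishing argument. We obtain a morphism
\[
\chi\colon\Yc\lra C^\bullet(T;\Omega^\bullet),
\]
sending $c_i$ and $c_i'$ to the Chern forms of $\nabla$ and $\nabla'$, and $h_i$
to the transgression form of the segment joining them.

The composite $\chi\phi$ extends to a morphism of $\Omega^\bullet$-algebras
$\Omega^\bullet\otimes\Sym V\to C^\bullet(T;\Omega^\bullet)$. Such a morphism is
the same as a twisting cochain on $C_\bullet(T)$ with values in $\sen$. This
cochain has no component of arity $0$, since $V$ lies in degrees $>n$. It is
therefore a local morphism $f\colon T\to\sen$.

\begin{thm}\label{thm:lie}
There are quasi-isomorphisms $C_\bullet(T)\to C_\bullet(\sen)$ and
\[
C^\dagger_\bullet(T)\lra C^\dagger_\bullet(\sen)\longleftarrow C_\bullet(\sen^\dagger),
\]
compatible with the maps from algebraic to overconvergent objects.
\end{thm}

\begin{proof}
We check the hypothesis of Theorem \ref{thm:local} for $f$. Taking the value of
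the $0$-form component is a strict morphism from the jets of $\sen$ to
$B\otimes L$. By the formal Poincar\'e lemma, and the filtrations by the degree in
$L$ and by word length, it induces a quasi-isomorphism
$B\otimes\Sym^{\geq1}V\to\Jc(\sen)$. It remains to consider the composite
\[
B\otimes\Sym^{\geq1}V\lra\Jc(T).
\]
The question is local on $X$. In \'etale coordinates the target is the reduced
part of $B\otimes C^\bullet(W_n)$. So in each degree the map on cohomology is a
matrix over $B$, and we can test its invertibility at closed points $x$.

At $x$ the map is $\Sym V\to\Yc_0\to C^\bullet(W_n)$, over the residue field. The
second arrow is defined by the connection $v\mapsto-(\nabla v)(x)$. Since $\nabla$
is torsion-free, there are formal coordinates in which its Christoffel symbols
vanish at $x$. In these coordinates our connection is the standard projection
$W_n\to\mathfrak{gl}_n$. Both arrows are therefore quasi-isomorphisms, and Theorem
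\ref{thm:local} applies.

Finally, filter $C_\bullet(\sen^\dagger)\to C^\dagger_\bullet(\sen)$ by word
length and then by the total degree in $L$. These filtrations are finite in each
degree. On the associated graded, the map is obtained from \eqref{eq:kunneth} by
tensoring with $L[1]^{\otimes k}$ and taking $S_k$-coinvariants. So it is a
quasi-isomorphism.
\end{proof}

\begin{cor}\label{cor:lie}
The spaces $U_k=H_k(C_\bullet^\dagger(T))$ are finite-dimensional. We have $U_k=0$
for $0<k\leq n$, and $U_{n+1}\simeq H^n_\DR(X^\dagger)\otimes L_{2n}$. If
$H^\bullet_\DR(X)\to H^\bullet_\DR(X^\dagger)$ is bijective, then so is
$H_k^\Lie(T)\to U_k$.
\end{cor}

\begin{proof}
The homology of the complex $\sen^\dagger$ is finite-dimensional in each degree
and lies in degrees $\geq n$. As $L$ is minimal, its lowest term is
$H^n_\DR(X^\dagger)\otimes L_{2n}$. Words of length $\geq2$ in
$C_\bullet(\sen^\dagger)$ have degree $\geq2n+2>n+2$. This gives the first three
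claims. Under the last assumption $\sen\to\sen^\dagger$ is a quasi-isomorphism,
and so is the induced map on chains.
\end{proof}

\section{The group of automorphisms}\label{s:group}

\subsection{Compact subgroups}

\paragraph{Operators of bounded growth.}
For $m,j\geq1$ consider the compact modules
\[
A^{(j)}_{d,m}=\Bigl\{\sum\nolimits_{i\geq j}p^ia_i\Bigm| a_i\in F_{d+mi}\Bigr\}\subset\wh A .
\]
Let $\Ec_m^{(j)}$ be the set of $\ZZ_p$-linear operators $u$ on $\wh A$ with
$u(F_d)\subset A^{(j)}_{d,m}$ for all $d$. Put $\Ec_m=\Ec_m^{(1)}$. With the
topology of pointwise convergence, $\Ec_m$ is a compact algebra without unit. It
is clear from the definition that
\begin{equation}\label{eq:E}
\Ec_m^{(j)}\Ec_m^{(j')}\subset\Ec_m^{(j+j')},\qquad
\Ec_m^{(j)}\subset p^{\lfloor3j/4\rfloor}\Ec_{4m}.
\end{equation}

Let $G_m$ be the set of algebra endomorphisms of $\wh A$ lying in $1+\Ec_m$. Let
$\len_m$ be the set of derivations lying in $\Ec_m$. Membership can be checked on
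the generators. The conditions are $g(x_i)-x_i\in A^{(1)}_{1,m}$ and
$v(x_i)\in A^{(1)}_{1,m}$, respectively.

The geometric series shows that $G_m$ is a group. It is a pro-$p$ group, being the
inverse limit of its images in the $\Aut(A/p^N)$, which are finite $p$-groups.
Since $\bigcup_mA^{(1)}_{1,m}=pA^\dagger$, we have $G=\bigcup G_m$. The $\len_m$
are compact Lie algebras forming an exhaustion of $T^\dagger$. Another choice of
generators gives cofinal sequences. By Lemma \ref{lem:tensor},
\begin{equation}\label{eq:chains}
C^\dagger_\bullet(T)=\varinjlim_m\ \wh\Lambda^\bullet(\len_m)[1/p].
\end{equation}

\paragraph{Congruence subgroups.}
For $s\geq2$, the exponential and the logarithm are inverse homeomorphisms between
$p^s\Ec_m$ and $1+p^s\Ec_m$. They exchange derivations and automorphisms. Thus
\[
H_{m,s}:=G_m\cap(1+p^s\Ec_m)=\exp(p^s\len_m)
\]
is a group of the kind studied in Chapter \ref{s:laz}. On the other hand,
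\[
N_{m,s}:=\on{Ker}\bigl\{G_m\to\Aut(A/p^{s+1})\bigr\}
\]
is an open normal subgroup of $G_m$.

\begin{lem}\label{lem:interleave}
For all $m,s$ there is $m'$ such that $H_{m,s}\subset N_{m,s}\subset H_{m',s}$.
\end{lem}

\begin{proof}
The first inclusion holds because the operators in $\Ec_m$ vanish modulo $p$. Let
$g\in N_{m,s}$. Write $g(x_i)-x_i=a+b$ with $a\in F_{1+ms}$ and
$b\in A^{(s+1)}_{1,m}$. Then $a$ lies in $F_{1+ms}\cap p^{s+1}\wh A$. This is a
finitely generated $\ZZ_p$-module, and $A/p^{s+1}=\wh A/p^{s+1}$. So it is
contained in $p^{s+1}F_c$ for some $c$ independent of $g$.

For $m'=\max(c,(s+1)m)$ we get $g(x_i)-x_i\in p^sA^{(1)}_{1,m'}$. Expanding
products, we find $(g-1)F_d\subset p^sA^{(1)}_{d,m'}$ for all $d$. That is,
$g\in H_{m',s}$.
\end{proof}

\begin{lem}\label{lem:trivial}
The group $G$ acts trivially on $U_k$.
\end{lem}

\begin{proof}
Let $g\in G_m$. By \eqref{eq:E}, the series $v=\log g$ converges in $\Ec_{4m}$. So
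$v\in\len_{4m}$. For $l\geq4m$, the operator $(\on{ad}v)^j$ maps $\len_l$ into
$p^{\lfloor3j/4\rfloor}\len_{4l}$, again by \eqref{eq:E}.

Let $\theta$ be the action of $v$ on chains. By the Leibniz rule, $\theta^j$ maps
$\wh\Lambda^k\len_l$ into $p^{\lfloor3j/4\rfloor-k}\,\wh\Lambda^k\len_{4l}$. Since
$p$ is odd, $v_p((j+1)!)\leq j/2$. Hence
\[
\varphi=\sum_{j\geq0}\frac{\theta^j}{(j+1)!}
\]
converges to an endomorphism of the complex \eqref{eq:chains}. We have
$g-1=e^\theta-1=\theta\varphi$. By Cartan's formula $\theta$ is homotopic to zero,
and hence so is $g-1$.
\end{proof}

\subsection{Main result}

\begin{thm}\label{thm:main}
The van Est map induces an isomorphism $H^k(G,K)\simeq U_k^*$ for every $k$. More
precisely, the tower $H^k(G_m,K)$ is pro-isomorphic to $U_k^*$.
\end{thm}

\begin{proof}
Take $s\geq s(k)$. We have isomorphisms of pro-objects, indexed by $m$,
\[
\bigl\{H^k(N_{m,s},K)\bigr\}\simeq\bigl\{H^k(H_{m,s},K)\bigr\}
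\simeq\bigl\{H^k_\Lie(p^s\len_m,K)\bigr\}\simeq U_k^*.
\]
The first comes from Lemma \ref{lem:interleave} and the second from Theorem
\ref{thm:lazard}. The third is Lemma \ref{lem:baire}(a), which applies by
\eqref{eq:chains} and Corollary \ref{cor:lie}.

The group $G_m$ acts by conjugation on all terms of index $\geq m$, compatibly
with these isomorphisms. For large $l$, the image of $H^k(N_{l,s},K)$ in
$H^k(N_{m,s},K)$ equals the image of $U_k^*$. By Lemma \ref{lem:trivial} it
consists of $G_m$-invariants. As $N_{m,s}$ has finite index in $G_m$,
\[
H^k(G_m,K)=H^k(N_{m,s},K)^{G_m}.
\]
So the restriction maps $H^k(G_m,K)\to H^k(N_{m,s},K)$ are injective and form a
pro-isomorphism. This proves the second statement, for all $k$.

The cochain complex of $G$ is the inverse limit of those of the $G_m$. The
transition maps are surjective, because a continuous function extends from a
closed subset of a profinite set. The towers of cohomology are pro-constant, so
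there is no $\varprojlim^1$ term. This proves the first statement.
\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Theorem \ref{thm:main} with Theorem \ref{thm:lie} and Corollary
\ref{cor:lie}. The last formula of (c) then follows from the main theorem of
\cite{HK}, which states that
$H^\bullet_\Lie(T(X))\otimes\CC\simeq H^\bullet(\Sect(\underline Y_X/X_{\rm an}),\CC)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $A=\ZZ_p[y_1,\dots,y_n]$. The Poincar\'e lemma holds for both $X$ and
$X^\dagger$, so $U_k=H_k^\Lie(T)$. The Euler field makes all components of nonzero
weight acyclic. Hence $H_k^\Lie(T)^*=H^k_\Lie(W_n)$, which is the first claim.

The affine group is connected and acts rationally on $C_\bullet(T)$. Its Lie
algebra lies in $T$. So $\Aff_n(K)$ acts trivially on $U_k$. The group
$\Aff_n(\ZZ_p)$ normalizes $G_1$, which has finite index in
$\widetilde G_1=\Aff_n(\ZZ_p)\cdot G_1$. Therefore the restriction to $G_1$ of a
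class in $H^k(G,K)$ extends uniquely to $\widetilde G_1$.

Put $\Gamma=\Aut\,\ZZ_p[\![x_1,\dots,x_n]\!]$. Substituting $x=py$ turns
$\sigma\in\Gamma$ into the automorphism $y\mapsto p^{-1}\sigma(x)|_{x=py}$. Its
terms of degree $j\geq2$ are divisible by $p^{j-1}$. This defines a continuous
homomorphism $\Gamma\to\widetilde G_1$. Renaming $y$ as $x$ defines a homomorphism
$G\to\Gamma$, continuous on each $G_m$. We obtain maps
\[
H^k(G,K)\lra H^k(\Gamma,K)\lra H^k(G,K).
\]
The composite $G\to\Gamma\to\widetilde G_1$ sends $H_{m,s+1}$ into $H_{1,s}$. On
Lie algebras it is given by the dilation by $p$, which acts trivially on $U_k$. By
naturality in Theorem \ref{thm:lazard}, the composite on cohomology is the
identity.
\end{proof}

\subsection{Consequences and examples}

\paragraph{Finite groups.}
The classes of Theorem A are visible at finite level.

\begin{cor}\label{cor:finite}
Fix $k$ and let $b=\dim H^k(G,K)$. There are $m$, $c$ and classes
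$\gamma_1,\dots,\gamma_b\in H^k(G_m,\ZZ_p)$, rationally restricted from a basis of
$H^k(G,K)$, with the following property. For each $t\geq c$ there is $N$ such that
the $\gamma_i$ modulo $p^t$ come from the finite $p$-group
$\on{Im}\{G_m\to\Aut(A/p^N)\}$. Every relation $\sum a_i\gamma_i=0$ among them
modulo $p^t$ has all $a_i$ divisible by $p^{t-c}$.
\end{cor}

\begin{proof}
Take $s\geq s(k)$. Choose $m$ so that a basis of $U_k$ is represented by cycles
$z_j\in\wh\Lambda^k(p^s\len_m)$. Let the $\gamma_i$ be integral classes which are
rationally $p^c$ times the dual basis. Cohomology modulo $p^t$ is the direct limit
over finite quotients, which gives $N$. A relation means that $\sum a_i\gamma_i$
is divisible by $p^t$ in $H^k(G_m,\ZZ_p)$. Restrict it to $H_{m,s}$, apply
$I^{-1}$, which preserves integrality, and evaluate on $z_j$. We get
$p^ca_j\in p^t\ZZ_p$.
\end{proof}

\begin{rem}\label{rem:finite}
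The top space $H^{n^2+2n}_\Lie(W_n)$ has a basis $h_1\cdots h_nc_J$, where $J$
runs over the partitions of $n$, see \cite{Fu}. Each of these cochains is
divisible by the volume form on the space of $1$-jets of vector fields at $0$. So
it vanishes on every subalgebra which does not surject onto the $1$-jets. A
finite-dimensional subalgebra which does surject is conjugate to the affine or to
the projective algebra \cite{KN}. Thus all finite-dimensional subalgebras together
detect at most a one-dimensional quotient of this space. Theorem B detects the
whole of it.
\end{rem}

\paragraph{Exotic classes.}
Let $A=\ZZ_p[x_1,\dots,x_n]$ and let $\gen\subset W_n$ be any closed graded
subalgebra. Let $\len_m^\gen\subset\len_m$ consist of the fields whose Taylor
series at $0$ lies in $\gen$. A nonzero class $\alpha\in H^k_\Lie(\gen)$ is nonzero
on some cycle of polynomial fields. So, by Theorem \ref{thm:lazard}, the class
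$I\alpha$ is nonzero on the pro-$p$ group $\exp(p^s\len^\gen_m)$ for $s\geq s(k)$
and large $m$. For Hamiltonian $\gen$ these groups consist of symplectomorphisms.
In particular, the exotic classes of Gelfand, Kalinin and Fuchs \cite{GKF} are
nonzero on compact groups of $p$-adic symplectomorphisms.

\paragraph{Curves.}
For $n=1$ the space $V$ is one-dimensional, of degree $3$, and $\sen^\dagger$ is
abelian. Suppose that $H^0_\DR(X^\dagger)=K$ and $\dim H^1_\DR(X^\dagger)=\nu$.
Then, whatever the reduction of the curve,
\[
\sum_kq^k\dim H^k(G,K)=\frac{1+q^3}{(1-q^2)^\nu}.
\]
The class of degree $3$ is the $p$-adic Godbillon-Vey class. The classes of degree
$2$ are central extensions of Virasoro type.

The assumption in Theorem A(c) cannot be dropped. For
$A=\ZZ_p[x,1/(x(x-p))]$ the space $X^\dagger$ is the circle $|x|=1$, so $\nu=1$.
On the other hand, $H^2_\Lie(T(X))$ has dimension $2$.

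\paragraph{Tori.}
Let $A=\ZZ_p[x_1^{\pm1},\dots,x_n^{\pm1}]$. Theorem A(c) applies and the tangent
bundle is trivial. Hence $H^\bullet(G,K)$ is the cohomology of the space of maps
from $(S^1)^n$ to $Y_n$. The first nonzero group of positive degree is
$H^{n+1}(G,K)$. Its dimension is one less than the number of partitions of $n+1$.

\end{document}
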